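\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LL}{\mathcal L}
\newcommand{\St}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Spontaneous Motion and the Threshold for Uniqueness\\ in the Two-Dimensional Oldroyd-B System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the unforced, viscous, incompressible Oldroyd-B system in the plane need not be unique. The fluid starts at rest, with a positive definite conformation tensor which is smooth except for a logarithmic singularity at one point. It may stay at rest, or it may start to move. All these solutions satisfy the energy equality and have bi-Lipschitz particle maps. The threshold is exact: every state of rest with stress and pressure of size $O(S(|x|))$ has a unique evolution in this class if and only if $\int_0^1 dr/(rS(r))=\infty$.
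\end{abstract}

\section{Introduction}

A dilute polymer solution is described by a velocity, which is driven by an added stress, and by the added stress, which is carried and deformed by the velocity. The basic model is the Oldroyd-B system
\begin{equation}\label{sys}
\left\{\begin{gathered}
\pa_tu+u\cdot\na u-\nu\Delta u+\na p=\dv\sigma,\qquad \dv u=0,\\
\pa_t\sigma+u\cdot\na\sigma=(\na u)\sigma+\sigma(\na u)^T-2k\sigma+\gamma\big(\na u+(\na u)^T\big),
\end{gathered}\right.
\end{equation}
with constants $\nu,\gamma>0$ and $k\ge0$. The physical states are those in which the conformation tensor $\sigma+\gamma I$ is positive definite.

Chemin and Masmoudi \cite{CM} proved local well-posedness in $H^s(\R^d)$, $s>d/2$. The Lagrangian-Eulerian method of Constantin \cite{C}, in the form given by Constantin and La \cite{CL}, needs very little regularity of the stress. It gives local existence and uniqueness for $u_0\in C^{1+\alpha}\cap W^{1,p}$ and $\sigma_0\in C^\alpha\cap L^p$, for every $\alpha\in(0,1)$. This leaves the question of how far uniqueness extends toward the class of finite energy. In two dimensions one might expect it to extend a long way, because the first line of \eqref{sys} has a unique finite energy solution for any prescribed $\sigma\in L^2_{t,x}$.

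We show that uniqueness fails just beyond bounded stress. Call a symmetric matrix field $\sigma_0$ an \emph{equilibrium} if $\dv\sigma_0=\na p_0$ for some function $p_0$. Then
\begin{equation}\label{rest}
u=0,\qquad \sigma=e^{-2kt}\sigma_0
\end{equation}
solves \eqref{sys}. We construct equilibria on $\R^2$ with $|\sigma_0(x)|\le C|\log|x||^{1+\delta}$ near the origin, from which the fluid can also start to move by itself. The stress and the velocity gradient stay bounded in every $L^p$, $p<\infty$. We also find the exact growth at which this becomes possible.

Nonuniqueness caused by instability was first proved with an external force, by Vishik \cite{V} for the Euler equations and by Albritton, Bru\'e and Colombo \cite{ABC} for the Navier-Stokes equations. For the unforced Navier-Stokes equations in three dimensions see \cite{HWY}. The closest works to ours are the recent proofs of nonuniqueness for the unforced planar Euler equations with unbounded vorticity, by Coiculescu \cite{Co}, Choi \cite{Ch}, and Hou, Qin, Song and Zhang \cite{HQSZ}. The datum in \cite{Co} is a steady state supported on separated annuli, and \cite{HQSZ} includes a sharp dichotomy for arrays of vortices. Our use of a steady state with structure at infinitely many scales has its precedent there. For compressible Oldroyd-type models, nonunique weak solutions are constructed in \cite{LQZZ}. We know of no earlier example for \eqref{sys} with velocities close to the Lipschitz class.

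The Euler examples do not carry over to \eqref{sys}. The instability must now be elastic, since the planar Navier-Stokes equations are well posed. Moreover, there is no transported quantity like the vorticity, and no large data theory, to control a small structure after it has become unstable. We therefore design a prestressed cell which buckles, in the sense of Biot \cite{B}, and whose buckling stops at a small amplitude provided it starts in the right direction. We nest copies of this cell, with radii $\ell_n\to0$ and stresses $\mu_n\to\infty$. Their amplitudes behave like solutions of
\[
\frac1{\mu_n}\frac{da_n}{dt}=\lambda a_n-ba_n^2+\kappa\Big(\frac{\ell_{n+1}}{\ell_n}\Big)^3a_{n+1},\qquad \lambda,b,\kappa>0 .
\]
Each cell pushes the next larger one in the right direction, and that cell buckles after a time of order $\mu_n^{-1}\log(\ell_n/\ell_{n+1})$. If these times are summable, a disturbance arrives from $n=\infty$ in finite time. This model only serves as a guide; all estimates below are for the full system.

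\section{The Lagrangian-Eulerian formulation}

We work on $\R^2$. We write $(\na u)_{ij}=\pa_ju_i$ and take the divergence of a matrix row by row. Let $X=\mathrm{Id}+\zeta$ be the particle map, and put
\[
F=\na X,\qquad A=F^{-T}=I+\cof\na\zeta,\qquad \text{where }\ \cof H=(\tr H)I-H^T .
\]
Conservation of area is the identity
\begin{equation}\label{area}
\dv\zeta=-\det\na\zeta .
\end{equation}
With $c_0=\sigma_0+\gamma I$, integration of the stress equation along particle paths gives
\begin{equation}\label{stress}
(\sigma+\gamma I)\circ X=FMF^T,\qquad M(t)=e^{-2kt}c_0+2k\gamma\int_0^te^{-2k(t-t')}(A^TA)(t')\,dt' .
\end{equation}
We say that $(u,\sigma)$ is a \emph{Lagrangian solution} on $[0,T]$ if $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ solves the first line of \eqref{sys} weakly, $u$ has a flow $X(t)$ of area preserving, uniformly bi-Lipschitz homeomorphisms with $X(0)=\mathrm{Id}$, and $\sigma$ is given by \eqref{stress}.

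\begin{theorem}\label{main}
Let $\nu,\gamma>0$ and $k\ge0$. Let $S:(0,\infty)\to[1,\infty)$ be nonincreasing, with $S(r)\le C(1+\log^2r)$. Consider the data $u_0=0$ and $\sigma_0$, where
\begin{equation}\label{class}
\dv\sigma_0=\na p_0,\qquad \sigma_0,\ p_0\text{ have compact support},\qquad |\sigma_0(x)|+|p_0(x)|\le CS(|x|).
\end{equation}

\textup{(a)} If $\int_0^1\frac{dr}{rS(r)}=\infty$, then for all such data \eqref{rest} is the only Lagrangian solution.

\textup{(b)} If $\int_0^1\frac{dr}{rS(r)}<\infty$, there are $T>0$ and $\sigma_0\in C^\infty(\R^2\setminus\{0\})$ satisfying \eqref{class}, with $\sigma_0+\gamma I$ uniformly positive definite, for which the following holds. For every $t_0\in[0,T)$ there is a Lagrangian solution on $[0,T]$ which equals \eqref{rest} for $t\le t_0$ and has $X(t)\ne\mathrm{Id}$ for $t_0<t\le T$. These solutions satisfy \eqref{sys} in the sense of distributions and have positive definite conformation tensor. They obey
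\begin{equation}\label{bounds}
|\sigma|+|\na u|+|x|\big(|\na\sigma|+|\na^2u|\big)\le CS(|x|)(1+|x|)^{-5/2}
\end{equation}
and the energy equality
\begin{equation}\label{energy}
\int\big(|u|^2+\tr\sigma\big)(t)\,dx+\int_0^t\!\!\int\big(2\nu|\na u|^2+2k\tr\sigma\big)\,dx\,dt'=\int\tr\sigma_0\,dx .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{bounds}, $\sigma$ and $\na u$ are bounded in $L^p$ for all $1\le p<\infty$ and in $H^s$ for all $s<1$, and $u$ is bounded in $C^\beta$ for all $\beta<1$. In particular the Sobolev exponent required of the stress in \cite{CM} cannot be lowered below $d/2=1$. The support of $\sigma_0$ and the norm $\norm{\na X-I}_{L^\infty}$ can be taken arbitrarily small. Adding a periodic third variable gives examples in three dimensions. The solutions are local in time. The theorem does not decide uniqueness for bounded stresses out of equilibrium, or for the non-resistive MHD system, which is also covered by \cite{CL}.
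\end{remark}

A dilation reduces the theorem to $\nu=1$, which we assume from now on. For an equilibrium $c$ with $\dv c=\na p$, define
\begin{equation}\label{Ldef}
\LL_cv=\dv(\na v\,c)-(\cof\na v)\na p=\dv(\na v\,c-p\cof\na v).
\end{equation}
This operator is formally symmetric, it depends linearly on $c$, and $\LL_I=\Delta$. Piola's identity gives $(\dv\sigma)\circ X=\dv(FM)$. Also $\dv(Fc_0)=A\na p_0+\LL_{c_0}\zeta$, and $(A\na p_0)\circ X^{-1}$ is a gradient. After a change of pressure, \eqref{sys} therefore becomes
\begin{equation}\label{eul}
\pa_tu+u\cdot\na u-\Delta u+\na p=f\circ X^{-1},\qquad\dv u=0,\qquad \pa_t\zeta=u\circ X,
\end{equation}
\begin{equation}\label{force}
f=e^{-2kt}\LL_{c_0}\zeta+2k\gamma\int_0^te^{-2k(t-t')}\dv\big(F(t)(A^TA)(t')\big)\,dt' .
\end{equation}
Let $U$ be the solution of the steady Stokes system with force $f\circ X^{-1}$. Put $V=U\circ X$ and $R=(u-U)\circ X$, and let $\pi$ be the steady pressure composed with $X$. Then
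\begin{equation}\label{lag}
\pa_t\zeta=V+R,\qquad -\Delta V+\na\pi=f+\mathcal F(\zeta,V,\pi),\qquad \dv V=-\cof\na\zeta:\na V,
\end{equation}
where
\[
\mathcal F(\zeta,V,\pi)=\dv\big(\na V(A^TA-I)\big)-(\cof\na\zeta)\na\pi .
\]
The term $R$ contains the effect of inertia. Theorem \ref{main} is proved in Section \ref{final}.

\section{Functions, operators, equilibria}

We identify $x$ with $z=re^{i\theta}$, and vectors with complex numbers. In the construction, all fields are equivariant under the group generated by $z\mapsto e^{2\pi i/3}z$ and $z\mapsto\bar z$. A field is called \emph{solenoidal} if it equals $\na^\perp\psi$ with $\psi=\sum_{m=3,6,\dots}\psi_m(r)\sin m\theta$. Every equivariant, continuous, divergence-free field on $\R^2$ is solenoidal.

For $j=0,1,2$ and a positive weight $w$ we set
\[
|v|_j(r)=r^{2-j}\norm{v(r\,\cdot)}_{C^{j+1/2}(\{1/2\le|x|\le2\})},\qquad \norm v_{j,w}=\sup_{r>0}\frac{|v|_j(r)}{w(r)} .
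\]
We write $\norm v_{j,s}$ when $w=r^s$. Equations in these spaces are posed on $\R^2\setminus\{0\}$. The normalization gives
\begin{equation}\label{prod}
\begin{gathered}
|\na v|_j\le C|v|_{j+1},\qquad |(\na\zeta)v|_j\le Cr^{-1}|\zeta|_2|v|_j\qquad(j=0,1),\\
|u\cdot\na v|_0\le Cr|u|_2|v|_2,\qquad |v|_0\le Cr^2|v|_2 .
\end{gathered}
\end{equation}
We say that $w$ has \emph{slopes in} $[s_1,s_2]$ if $\frac13(r'/r)^{s_1}\le w(r')/w(r)\le3(r'/r)^{s_2}$ for $r<r'$. When $\norm\zeta_{2,1}$ is small, composition with $X$ or $X^{-1}$ is bounded in the norms with such weights, by the chain rule.

\begin{lemma}\label{stokes}
\textup{(i)} Let $w$ have slopes in $[-\frac74,\frac74]$. If $\norm f_{0,w}<\infty$, then $-\Delta v+\na\pi=f$ has a unique solenoidal solution $v=\St f$ with $\norm v_{2,w}<\infty$. It does not depend on $w$, and $\norm v_{2,w}+\norm{\na\pi}_{0,w}\le C\norm f_{0,w}$.

\textup{(ii)} Let $w$ have slopes in $[\frac12,\frac32]$, or let $w=r^{-3/2}$. Put $\PP=-\St\Delta$. If $\norm v_{2,w}<\infty$, then
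\[
\norm{v-\PP v}_{2,w}\le C\norm{\dv v}_{1,w},\qquad
\norm v_{2,w}+\norm{\na\pi}_{0,w}\le C\big(\norm{-\Delta v+\na\pi}_{0,w}+\norm{\dv v}_{1,w}\big).
\]

\textup{(iii)} Let $|s|\le\frac74$. For solenoidal initial data, $\pa_tu-\Delta u+\na p=f$ has a unique solenoidal solution bounded in $\norm\cdot_{2,s}$. It does not depend on $s$, and
\[
\sup_{t'\le t}\big(\norm u_{2,s}+\norm{\pa_tu}_{0,s}\big)\le C\Big(\norm{u(0)}_{2,s}+\sup_{t'\le t}\norm f_{0,s}\Big).
\]
\end{lemma}

\begin{proof}
On functions whose angular frequencies are nonzero multiples of $3$, the Laplacian has the Green function
\[
-\frac1{2\pi}\sum_{m=3,6,\dots}\frac1m\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^m\cos m(\theta-\theta').
\]
Let $\tilde w$ have slopes in $[-\frac{11}4,\frac{11}4]$. Summing over dyadic annuli gives $|\Delta^{-1}\varphi|\le C\tilde w$ if $|\varphi|\le r^{-2}\tilde w$. With the derivative placed on the kernel, it gives $|\Delta^{-1}\curl f|\le C\tilde w$ if $|f|\le r^{-1}\tilde w$. Interior Schauder estimates give the corresponding H\"older bounds. No nonzero harmonic function with these frequencies is $O(\tilde w)$, which gives uniqueness.

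For (i), put $\varphi=\Delta^{-1}\curl f$ and $v=-\na^\perp\Delta^{-1}\varphi$. The field $f-\na^\perp\varphi$ is curl-free and has no circulation, by the reflection symmetry. Hence it is a gradient.

For (ii), let a bar denote the angular mean. Then $(r\bar v_r)'=r\,\overline{\dv v}$. We integrate this from $0$ in the first case and from $\infty$ in the second. It follows that the gradient field $v'=\bar v_re_r+\na\Delta^{-1}(\dv v-\overline{\dv v})$ satisfies $\norm{v'}_{2,w}\le C\norm{\dv v}_{1,w}$. The field $v-v'$ is solenoidal, so it equals $\PP v$ by (i). The second estimate follows from the first and (i).

For (iii), the stream function solves $\pa_t\psi-\Delta\psi=\varphi=O(r^{s-1})$ in the sector $0<\theta<\pi/3$, with zero boundary values. The function $\Theta=\cos(2.9(\theta-\pi/6))$ has a positive lower bound there, and $-\Delta(r^{s+1}\Theta)\ge cr^{s-1}$. By comparison, the solution given by the Dirichlet heat kernel is $O(r^{s+1})$, uniformly in time. The barrier $(r^{2.8}+r^{-2.8})\Theta$ gives uniqueness. Extend $\psi$ by odd reflection. Interior Schauder estimates for the heat equation, with forcing in $L^\infty_tC_x^{1/2}$ and solution in $L^\infty_tC_x^{2+1/2}$ (see \cite{Br}), apply to $\na\psi$ on cylinders of radius $r/4$ and complete the proof.
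\end{proof}

We now construct the cell. Let $\mathcal H$ be the Hilbert space of equivariant divergence-free fields on $\R^2$ with the inner product $\langle v,v'\rangle=\int\na v:\na v'$. Let $D$ be a smooth, compactly supported equilibrium, $\dv D=\na p$, which is a constant multiple of $I$ near the origin. The operator $K_D=\St\LL_D$ is bounded and self-adjoint on $\mathcal H$, with
\begin{equation}\label{form}
\langle K_Dv,v\rangle=-\int\big(\tr(\na v\,D\,\na v^T)+\na^2p:v\otimes v\big).
\end{equation}
The last term is a compact form. Let $\Lambda(D)$ be the top of the spectrum of $K_D$. If $\Lambda(D)I+D$ is positive definite everywhere, then $\Lambda(D)$ is an isolated eigenvalue of finite multiplicity. In complex notation, for a scalar function $\beta$,
\begin{equation}\label{iso}
\int v'\cdot\LL_{\beta I}v=-4\int\beta\operatorname{Re}\big(\bar\pa v\,\overline{\bar\pa v'}\big).
\end{equation}

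\begin{theorem}\label{cell}
There is a smooth equilibrium $D$ supported in the unit disk, equal to $dI$ on a disk $|x|\le\varkappa$ with $0.9\le d\le1.1$, which has the following properties. The matrix $I+D$ is positive definite, and $\Lambda(D)=1$ is a simple eigenvalue. A normalized eigenfunction $\phi$ is smooth and satisfies
\begin{equation}\label{phi}
\LL_{I+D}\phi=\na q,\qquad q(\infty)=0,\qquad |\phi|_2+|\na q|_0\le C\min(r^2,r^{-2}),\qquad\phi=\kappa_1\bar z^2+O(r^4).
\end{equation}
Moreover,
\begin{equation}\label{nondeg}
\kappa_1\ne0,\qquad \kappa_2:=\int\bar z^2\cdot\LL_D\phi\ne0,\qquad b:=-3\int q\det\na\phi>0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{A radial cell.} Every tensor $c_1(r)e_r\otimes e_r+c_2(r)e_\theta\otimes e_\theta$ is an equilibrium. Take a smooth positive definite one, $C_1$, which equals $2I$ near $0$ and $I$ near infinity, and has $c_1=1$, $c_2=\frac1{18}$ on a long annulus. On that annulus $p=\frac{17}{18}\log r+\mathrm{const}$. The field
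\[
v=\na^\perp(r\sin3\theta)=-3\cos3\theta\,e_r+\sin3\theta\,e_\theta
\]
has $\pa_rv=0$ and $\pa_\theta v=8\sin3\theta\,e_r$. So the angular mean of $\tr(\na v\,C_1\na v^T)+\na^2p:v\otimes v$ there is $(\frac{32}{18}-4\cdot\frac{17}{18})r^{-2}=-2r^{-2}$. Cutting off the stream function at the two ends of the annulus costs a bounded amount. If the ratio of the radii is large, we obtain $\Lambda(C_1-I)>1$.

Let $C_0=\beta(r)I$ have the same end values, with $\beta\ge1$. Then $\Lambda(C_0-I)\le0$ by \eqref{iso}. By continuity, some convex combination $I+D$ of $C_0$ and $C_1$ has $\Lambda(D)=1$.

The eigenfunctions are smooth, and they solve the homogeneous Stokes system near $0$ and near infinity. There the stream function is a convergent sum of terms $r^\alpha\sin m\theta$, with $\alpha\in\{m,m+2\}$ near $0$ and $\alpha\in\{2-m,-m\}$ near infinity. This gives \eqref{phi}, for this cell and for the perturbed cells below.

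On the positive real axis, $\bar\pa v$ is real for every equivariant $v$. The term $r^\alpha\sin m\theta$ contributes $-m(\alpha-1)r^{\alpha-2}$ to it, and these exponents are distinct. For radial $D$, each Fourier mode solves a regular linear differential equation of fourth order, so a nonzero eigenfunction cannot vanish near $0$ or near infinity. Hence:
\begin{equation}\label{U}
\parbox{0.82\textwidth}{For every nonzero top eigenfunction $\phi$, there are points of the positive axis arbitrarily close to $0$, and arbitrarily close to $\infty$, at which $\bar\pa\phi\ne0$.}
\end{equation}

We now make finitely many perturbations $D\to D+\delta\beta I$. Here $\beta\in C_c^\infty(\R^2\setminus\{0\})$ is invariant, and $\delta$ is small depending on $\beta$. We use analytic perturbation theory for isolated eigenvalues \cite{K}. Property \eqref{U} persists. Indeed, the new eigenfunctions are close in $\mathcal H$ to the old eigenspace, so they are nonzero on a fixed small disk and on a fixed exterior region, where they are analytic.

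\emph{Simplicity.} Suppose the multiplicity is at least two. Choose a point $x_0$ of the positive axis at which $\bar\pa\phi\ne0$ for one eigenfunction. Since $\bar\pa\phi(x_0)$ is real, another nonzero eigenfunction has $\bar\pa\phi(x_0)=0$. If $\beta$ concentrates near the orbit of $x_0$, the form \eqref{iso} on the eigenspace is not a multiple of the inner product. So the perturbation lowers the multiplicity of the top eigenvalue. After finitely many steps it is simple.

\emph{Nondegeneracy.} Put $\mathsf C=\Lambda I+D$ and $B=\int q\det\na\phi$, where $\LL_{\mathsf C}\phi=\na q$. Consider $\beta$ with $\int\beta|\bar\pa\phi|^2=0$, and let a prime denote $d/d\delta$ at $\delta=0$. Then
\begin{equation}\label{var}
\Lambda'=0,\qquad\LL_{\mathsf C}\phi'=-\LL_{\beta I}\phi+\na q' .
\end{equation}
We treat $\kappa_1$, $\kappa_2$, $B$ in this order. If the number under consideration vanishes, we find a field $G$, independent of $\beta$, such that $\int G\cdot\LL_{\beta I}\phi$ is a fixed multiple of its derivative. Suppose that this integral vanished for all the above $\beta$. Then \eqref{iso} would give a constant $c$ such that
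\begin{equation}\label{prop}
\bar\pa G=c\,\bar\pa\phi\quad\text{at all points of the positive axis where }\bar\pa\phi\ne0 .
\end{equation}
In each case we rule out \eqref{prop}. A small perturbation then makes the number nonzero, and keeps the preceding ones nonzero.

Suppose $\kappa_1=0$. Let $H_\rho=\na^\perp(\chi(r/\rho)r^{-1}\sin3\theta)$, where $\chi$ is a cutoff equal to $1$ near $0$ and $\rho$ is small. The function $r^{-1}\sin3\theta$ is biharmonic. So $\Delta H_\rho$ is a gradient plus a smooth field $f_\rho=\rho^{-4}f_1(\cdot/\rho)$ supported in an annulus. If $v$ solves the homogeneous Stokes system in a disk containing the support of $H_\rho$, then $\int v\cdot f_\rho$ does not change when $\rho$ decreases. Letting $\rho\to0$, we see that it is a fixed multiple of the coefficient of $\bar z^2$ in $v$. In particular $\int\phi\cdot f_\rho=0$. By the Fredholm alternative there is $G_1\in\mathcal H$ with $\LL_{\mathsf C}G_1=-(\Lambda+d)f_\rho$ modulo gradients. Put $G=H_\rho+G_1$. Given $\beta$, we can decrease $\rho$ without changing $G$, until $H_\rho$ vanishes on the support of $\beta$. Then \eqref{var} gives
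\[
(\Lambda+d)\int\phi'\cdot f_\rho=\int G\cdot\LL_{\beta I}\phi .
\]
The left side is a fixed multiple of $\kappa_1'$. On the axis $\bar\pa G=6r^{-3}+O(1)$ near $0$. By \eqref{U}, this contradicts \eqref{prop}.

Suppose $\kappa_2=0$. Then there is $G_1\in\mathcal H$ with $\LL_{\mathsf C}G_1=-\LL_D\bar z^2$ modulo gradients. With $G=\bar z^2+G_1$, \eqref{var} gives $\kappa_2'=\int G\cdot\LL_{\beta I}\phi$. On the axis $\bar\pa G=2r+O(1)$ near infinity, which again contradicts \eqref{prop}.

Suppose $B=0$. We solve
\[
\dv G=-\det\na\phi,\qquad \LL_{\mathsf C}G=(\cof\na\phi)\na q\quad\text{modulo gradients},\qquad \na G\in L^2 .
\]
After subtracting $-\na\Delta^{-1}\det\na\phi$, this is an equation in $\mathcal H$. Its compatibility condition, found by testing with $\phi$, is $3B=0$. So a solution exists, and it is smooth. By \eqref{var},
\[
\int q'\det\na\phi=\int G\cdot\na q'=\int G\cdot\LL_{\beta I}\phi-\int q\cof\na\phi:\na\phi' .
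\]
Thus $B'=\int G\cdot\LL_{\beta I}\phi$. Equivariance gives $G=g_1z+g_2\bar z^2+g_3z^2\bar z+O(r^4)$ with real coefficients. Since $\det\na\phi=-4\kappa_1^2r^2+O(r^4)$, we have $g_1=0$ and $g_3=\kappa_1^2$. On the axis, therefore,
\[
\bar\pa G=2g_2r+\kappa_1^2r^2+O(r^3),\qquad\bar\pa\phi=2\kappa_1r+O(r^3).
\]
As $\kappa_1\ne0$, this contradicts \eqref{prop}.

Finally, divide $D$ by $\Lambda$, which is close to $1$, and dilate. The sign of $b$ is fixed by replacing $(\phi,q)$ with $(-\phi,-q)$ if necessary.
\end{proof}

From now on $D$ and $\phi$ are fixed. For small $\lambda>0$ we put
\[
\mathsf C=(1-\lambda)I+D,\qquad\mathcal A=\St\LL_{\mathsf C}.
\]
On solenoidal fields $\mathcal A=K_D-1+\lambda$. By \eqref{phi}, $|\langle v,\phi\rangle|\le C\norm v_{2,s}$ for $|s|\le\frac74$. The same bounds justify integration by parts at $0$ and at infinity, which gives
\begin{equation}\label{dual}
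\langle\St f,\phi\rangle=\int\phi\cdot f,\qquad\langle\PP v,\phi\rangle=\langle v,\phi\rangle,\qquad
\int\phi\cdot\LL_{\mathsf C}v=\lambda\langle v,\phi\rangle-\int q\dv v .
\end{equation}

\begin{lemma}\label{semi}
There are $c,C>0$ such that, for $0<\lambda\le c$, $s\in\{1,-\frac32\}$, $t\ge0$ and solenoidal $v$,
\[
\norm{e^{t\mathcal A}v-e^{\lambda t}\langle v,\phi\rangle\phi}_{2,s}\le Ce^{-ct}\norm v_{2,s}.
\]
\end{lemma}

\begin{proof}
Cut off the stream function to write $v=v_0+v_1+v_\infty$. Here $v_0$ is supported in $r<\varkappa$, $v_\infty$ in $r>1$, and $v_1$ in a fixed annulus. Then $K_Dv_0=-dv_0$ and $K_Dv_\infty=0$. By \eqref{dual} these two fields are orthogonal to $\phi$, and the estimate for them is immediate.

Choose an interval $[-C,1-3c]$ containing the eigenvalues of all the matrices $-D(x)$, and the spectrum of $K_D$ in $\mathcal H$ other than $1$. Let $\omega$ run over the contour at distance $c$ from this interval. The fields $y=(\omega-K_D)^{-1}v_1$ are bounded in $\mathcal H$, and $\LL_{\omega I+D}\,y=\Delta v_1$ modulo gradients. The curl of this equation is an elliptic equation for the stream function, with symbol $|\xi|^2(\omega|\xi|^2+\xi\cdot D\xi)$. Near $0$ and near infinity it is the biharmonic equation. Interior Schauder estimates and the expansions used above give $|y|_2\le C\min(r^2,r^{-2})\norm v_{2,s}$. Integrating $e^{t(\omega-1+\lambda)}y$ over the contour proves the estimate for $v_1$.
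\end{proof}

\section{Bounds on velocities and displacements}

Assume that $\int_0^1dr/(rS(r))<\infty$. We use parameters which are chosen in the order
\[
h\ \text{small},\qquad K\ \text{large},\qquad\lambda\ \text{small},\qquad\eta\ \text{small},\qquad L\ \text{large}.
\]
Constants $c,C$, and those implied by $O(\cdot)$, do not depend on $\lambda,\eta,L$ unless this is shown by a subscript. The symbol $o(1)$ denotes a quantity which tends to zero as $L\to\infty$ with the other parameters fixed. All bounds are uniform in time and in all indices.

\paragraph{The initial stress.} Put
\[
Q=1+\frac d{1-\lambda}\in\Big[\frac74,\frac52\Big],\qquad\gamma_n=\gamma Q^n,\qquad\mu_n=\frac{\gamma_n}{1-\lambda},\qquad r_n=\tfrac12\sup\{r\le1:S(r)\ge\mu_n\}.
\]
Since $S(r)<\mu_n$ for $2r_n<r\le1$,
\[
\sum_n\frac1{\mu_n}\log\frac1{2r_n}\le\int_0^1\sum_{\mu_n>S(r)}\frac1{\mu_n}\,\frac{dr}r\le C\int_0^1\frac{dr}{rS(r)}<\infty .
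\]
Fix any $\ell_0\le r_0$, and define
\[
L_n=L+\sum_{j\ge0}3^{-j}\log\frac1{r_{n+1+j}},\qquad\epsilon_n=e^{-L_n},\qquad\ell_{n+1}=\epsilon_n\ell_n .
\]
Then $\ell_n\le r_n$ and $L_{n+1}\le3L_n$. Also $\sum L_n/\mu_n<\infty$, because $Q<3$. Choose $n_0\ge L$ so that
\begin{equation}\label{n0}
\frac4\lambda\sum_{n\ge n_0}\frac{L_n}{\mu_n}\le\frac1{2L}.
\end{equation}
Let $\hat\ell_n=(\operatorname{sgn}\kappa_1\kappa_2)^n\ell_n$. These signs orient each cell so that it pushes the next one in the right direction. The datum in Theorem \ref{main}(b) is
\begin{equation}\label{datum}
\sigma_0(x)=\sum_{n\ge0}\mu_nD(x/\hat\ell_n).
\end{equation}
Since $\gamma_{n+1}=\gamma_n+d\mu_n$, we have
\[
c_0=\mu_n\mathsf C(x/\hat\ell_n)\quad(\ell_{n+1}\le r\le\varkappa\ell_{n-1}),\qquad
c_0=\gamma_nI\quad(\ell_n\le r\le\varkappa\ell_{n-1}),
\]
with $\ell_{-1}=\infty$. So $c_0$ is uniformly positive definite. Let $\mu(r)=\mu_n$ for $\ell_{n+1}<r\le\ell_n$, and $\mu(r)=\mu_0$ for $r>\ell_0$. The weight $\mu$ has slopes in $[-\frac18,0]$, and $|\sigma_0|+|p_0|\le C\mu\le CS$. Thus \eqref{class} holds.

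\paragraph{Approximating solutions.} Fix $N>n_0$. In this section and the next, the sum \eqref{datum} is restricted to $n\le N$. We use the rescaled fields and amplitudes
\begin{gather*}
\zeta_j(x)=\frac{\zeta(\hat\ell_jx)}{\hat\ell_j},\qquad (V_j,R_j)(x)=\frac{(V,R)(\hat\ell_jx)}{\mu_j\hat\ell_j},\qquad
\pi_j(x)=\frac{\pi(\hat\ell_jx)}{\mu_j},\\
f_j(x)=\frac{\hat\ell_jf(\hat\ell_jx)}{\mu_j},\qquad a_j=\langle\zeta_j,\phi\rangle .
\end{gather*}
We solve \eqref{eul}, \eqref{force} with the last cell slightly displaced. Cutting off the stream function of $\phi$ gives a solenoidal $\tilde\phi\in C_c^\infty(\R^2\setminus\{0\})$ with $\norm{\tilde\phi-\phi}_{2,s}\le\eta$ for $s=1,-\frac32$. Let $\mathrm{Id}+\zeta_N(0)$ be the flow of $\tilde\phi$ at a time $\eta+O(\eta^2)$, chosen so that
\begin{equation}\label{init}
a_N(0)=\eta,\qquad\norm{\zeta_N(0)-\eta\phi}_{2,s}\le C\eta^2\quad(s=1,-\tfrac32).
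\end{equation}
We take $u(0)=U(0)$. This amounts to solving \eqref{sys} with smooth initial data.

The scale reached by the disturbance, and the stress at that scale, are
\[
\varrho(t)=\sup_{t'\le t}\norm{\zeta(t')}_{2,-3/2}^{2/5},\qquad\Sigma(t)=\mu(\varrho(t)).
\]
We work on time intervals on which
\begin{equation}\label{boot}
\norm\zeta_{2,1}\le h,\qquad\varrho\le\ell_{n_0},\qquad t\le1/L .
\end{equation}
There $1/\Sigma=o(1)$ and $\Sigma^2\varrho\le C\varrho^{3/4}=o(1)$. Also $|\zeta|_2\le\min(r,\varrho^{5/2}r^{-3/2})$. Put
\[
w_\varrho(r)=\varrho\min\big((r/\varrho)^{7/8},(r/\varrho)^{-3/2}\big).
\]
By \eqref{force}, at all times up to $t$,
\begin{equation}\label{fbound}
|f|_0\le C\min\big(\Sigma w_\varrho,\ r\mu(r)\big),\qquad |f-\LL_{c_0}\zeta|_0\le Ct\mu(r)\sup_{t'\le t}|\zeta(t')|_2 .
\end{equation}

\begin{lemma}\label{inertia}
A solution exists and can be continued as long as the inequalities \eqref{boot} are strict. It satisfies
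\begin{gather}
|u|_2+|V|_2+|\na\pi|_0\le C\min\big(\Sigma w_\varrho,\ r\mu(r)\big),\label{Vbound}\\
\norm R_{2,1}=o(1),\qquad\norm R_{2,1/2}\le C\Sigma^2\varrho^{5/2},\qquad\norm R_{2,-3/2}=o(1)\,\Sigma\varrho^{5/2}.\label{Rbound}
\end{gather}
\end{lemma}

\begin{proof}
Under \eqref{boot} we have $\norm f_{0,s}\le CB_s$ for $s=-\frac32,-1,1$, where $B_{-3/2}=1$, $B_{-1}=\ell_{n_0}=o(1)$ and $B_1=\mu_N$. Consider the solenoidal fields $\tilde u$ on $[0,t_1+\delta]$ which extend a solution already constructed on $[0,t_1]$, with $t_1=0$ allowed, and which satisfy
\[
\norm{\tilde u}_{2,s}+\norm{\pa_t\tilde u}_{0,s}\le C'B_s\qquad(s=-\tfrac32,-1,1).
\]
They form a convex set, compact for locally uniform convergence. If $\delta$ is small, their flows satisfy \eqref{boot}. Compute $f$ from the flow of $\tilde u$, and apply Lemma \ref{stokes}(iii) with the force $f\circ X^{-1}-\tilde u\cdot\na\tilde u$. By \eqref{prod},
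\begin{equation}\label{conv}
\norm{\tilde u\cdot\na\tilde u}_{0,s}\le C\norm{\tilde u}_{2,-1}\norm{\tilde u}_{2,s}=o(1)\norm{\tilde u}_{2,s}.
\end{equation}
For a suitable $C'$ this defines a continuous map of the set into itself, and Schauder's theorem gives a solution. The bounds do not depend on $t_1$, which proves the assertion on continuation.

Lemma \ref{stokes}, \eqref{fbound} and \eqref{conv} give \eqref{Vbound} for $V$ and $\na\pi$, and $|u|_2\le C\Sigma w_\varrho$. The bound $|u|_2\le Cr\mu(r)$ will follow from \eqref{Rbound}.

Since $\pa_t\zeta=u\circ X$, we have $|\pa_tf|_0\le C\mu(r)\Sigma w_\varrho$. Both $\mu(r)$ and $r^{-1}|\pa_t\zeta|_2$ are at most $C\Sigma(1+(\varrho/r)^{1/8})$. Take difference quotients in time in \eqref{lag}, apply Lemma \ref{stokes}(ii), and absorb the terms of order $h$. This gives
\[
\norm{\pa_tV}_{2,s}\le C\Sigma^2\varrho^{1-s}
\]
for $s=-\frac32$ and $s=\frac34$, and hence for all $s$ between them. The difference $e=u-U$ vanishes initially and solves
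\[
\pa_te-\Delta e+\na p'=-(\pa_tV)\circ X^{-1}-u\cdot\na e .
\]
By \eqref{prod}, the norm $\norm\cdot_{0,s+2}$ of the right side is at most $C\Sigma^2\varrho^{1-s}$ for the same $s$. Lemma \ref{stokes}(iii), with $s+2=1$ and $s+2=\frac12$, gives the first two bounds in \eqref{Rbound}.

The second bound implies $r^{3/2}|e|_2\le C\Sigma^{1/2}\varrho^{5/2}$ for $r\le\Sigma^{-3/4}$. For larger $r$, split $f=f'+f''$ with a cutoff at radius $1/\Sigma$. Then
\[
\norm{f'}_{0,-7/4}\le C\Sigma^{3/4}\varrho^{5/2},\qquad\norm{f''}_{0,-3/2}+\norm{u\cdot\na u}_{0,-3/2}\le C\Sigma^{1/8}\varrho^{5/2}.
\]
Split $u(0)=U(0)$ accordingly. For $r\ge\Sigma^{-3/4}$, Lemma \ref{stokes} gives
\[
r^{3/2}(|u|_2+|U|_2)\le C\varrho^{5/2}\big(\Sigma^{3/4}r^{-1/4}+\Sigma^{1/8}\big)\le C\Sigma^{15/16}\varrho^{5/2}.
\]
This proves the third bound.
\end{proof}

For fixed $N$, the displacement is Lipschitz in time in each norm in which we estimate it. Differential inequalities for its norms are understood in terms of difference quotients; no continuity in time of $R$ in these norms is needed.

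Next we compare the fluid with a uniform medium. By \eqref{area} and \eqref{lag},
\begin{gather*}
-\Delta(V+\gamma_j\zeta)+\na\pi=f-\gamma_j\Delta\zeta+\mathcal F,\\
\dv(V+\gamma_j\zeta)=-\cof\na\zeta:\na V-\gamma_j\det\na\zeta .
\end{gather*}
Let $w$ be as in Lemma \ref{stokes}(ii), with $\norm\zeta_{2,w}$ finite. Since $\norm V_{2,w}+\norm{\na\pi}_{0,w}\le C\norm f_{0,w}$, that lemma gives
\[
\norm{V+\gamma_j\zeta}_{2,w}\le Ch\gamma_j\norm\zeta_{2,w}+C\norm{f-\gamma_j\Delta\zeta}_{0,w}.
\]
For small $h$ it follows that
\begin{equation}\label{damp}
\frac d{dt}\norm\zeta_{2,w}\le-\frac{\gamma_j}2\norm\zeta_{2,w}+C\norm{f-\gamma_j\Delta\zeta}_{0,w}+\norm R_{2,w}.
\end{equation}

For $1\le j\le N$, let $J_j$ be the middle third of $[\ell_j,\ell_{j-1}]$ on the logarithmic scale. Let $\chi_0,\dots,\chi_N$ be a radial partition of unity which passes from $\chi_j$ to $\chi_{j-1}$ inside $J_j$, with $(r\pa_r)^i\chi_j=O(1/L)$ for $1\le i\le3$. Thus $\chi_0=1$ near infinity and $\chi_N=1$ near $0$. We keep the name $\chi_j$ after rescaling.

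\begin{lemma}\label{local}
Under \eqref{boot}, $|\zeta|_2(r)=o(1)\,r$ for $r$ within a bounded factor of any $J_j$. For $0\le j\le N$,
\begin{gather}
\norm{\chi_j\zeta_j-a_j\phi}_{2,1}\le Ca_j^2+o(1),\label{slave}\\
\mu_j^{-1}\pa_ta_j=\lambda a_j-ba_j^2+O\big((\lambda+|a_j|)a_j^2\big)+o(1).\label{ampl}
\end{gather}
In particular, once $a_j$ lies in $[\eta,2\lambda/b]$, it stays there.
\end{lemma}

\begin{proof}
Let $\rho\in J_j$ and $w=r\max(r/\rho,\rho/r)^{1/2}$. The tensor $c_0-\gamma_jI$ vanishes for $\ell_j\le r\le\varkappa\ell_{j-1}$, and $\mu$ has slopes in $[-\frac18,0]$. Together with \eqref{fbound}, this gives $\norm{f-\gamma_j\Delta\zeta}_{0,w}=o(1)\mu_j$. Also $\norm{\zeta(0)}_{2,w}$ and $\norm R_{2,w}$ are $o(1)$. The first assertion follows from \eqref{damp}.

Put $y=\chi_j\zeta_j$ and $Y=\chi_jV_j$, and let a dot denote $\mu_j^{-1}\pa_t$. The field $\chi_j\na\pi_j+(\pi_j-\bar\pi_j)\na\chi_j$, where $\bar\pi_j$ is the angular mean, is a gradient $\na P$. Multiplying \eqref{area} and \eqref{lag} by $\chi_j$, we obtain
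\begin{equation}\label{loc}
\begin{gathered}
-\Delta Y+\na P=\LL_{\mathsf C}y+\mathcal F(y,Y,P)+o(1),\qquad\dot y=Y+o(1),\\
\dv Y=-\cof\na y:\na Y+o(1),\qquad\dv y=-\det\na y+o(1),
\end{gathered}
\end{equation}
with errors measured with the weight $r$. Indeed, the commutators with $\chi_j$ are $O(1/L)$ by \eqref{Vbound}. Replacing $\zeta_j$ by $y$ in the nonlinear terms changes them only in $J_j\cup J_{j+1}$, where $\zeta$ is small. The remaining errors are covered by \eqref{fbound} and \eqref{Rbound}.

Write $\PP y=a\phi+\xi$ with $a=\langle y,\phi\rangle$. By \eqref{phi} and \eqref{Vbound}, both $a-a_j$ and $\dot a-\dot a_j$ are $o(1)$. Lemma \ref{stokes}(ii) gives $\norm Y_{2,1}+\norm{\na P}_{0,1}\le C\norm y_{2,1}+o(1)$, and then
\[
\norm{y-\PP y}_{2,1}+\norm{\PP\dot y-\mathcal A\PP y}_{2,1}\le C\norm y_{2,1}^2+o(1).
\]
By Lemma \ref{semi}, $\norm\xi_*=\sup_{t\ge0}e^{ct}\norm{e^{t\mathcal A}\xi}_{2,1}$ is an equivalent norm on the solenoidal fields orthogonal to $\phi$, and
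\begin{gather*}
\mu_j^{-1}\pa_t\norm\xi_*\le-c\norm\xi_*+C(a^2+\norm\xi_*^2)+o(1),\\
|\dot a-\lambda a|\le C(a^2+\norm\xi_*^2)+o(1).
\end{gather*}
Here $|a|+\norm\xi_*\le Ch$. If $C_1$ is large and $h$ is then small, the function $g=\norm\xi_*-C_1a^2$ satisfies $\dot g\le-\frac c2g+o(1)$. Initially $g\le o(1)$, by \eqref{init} for $j=N$ and because $y(0)=0$ for $j<N$. This proves \eqref{slave}, and fixes $h$.

Since $-\Delta(\lambda\phi)+\na q=\LL_{\mathsf C}\phi$, it now follows from \eqref{loc} that $(Y,\na P)=a(\lambda\phi,\na q)+O(a^2)+o(1)$. Test \eqref{loc} with $\phi$ and use \eqref{dual}. We find
\[
\dot a=\lambda a+a^2\int q\det\na\phi-a^2\int\phi\cdot(\cof\na\phi)\na q+O\big((\lambda+|a|)a^2\big)+o(1).
\]
The last integral equals $-2\int q\det\na\phi$, which gives \eqref{ampl}. The right side of \eqref{ampl} is positive near $a_j=\eta$ and negative near $a_j=2\lambda/b$.
\end{proof}

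\section{Propagation across scales}

The influence of one cell on the next is hidden in the error term of \eqref{ampl}. We now extract it. Put $\lambda'=\frac23\lambda$.

\begin{theorem}\label{cascade}
The parameters can be chosen, independently of $N$, so that for $n_0\le n\le N$ there is a time $t_n$ with the following properties. The solution exists on $[0,t_n]$ and satisfies \eqref{boot} strictly. Moreover,
\begin{gather}
a_n(t_n)=\eta,\qquad\eta\le a_j(t_n)\le\frac{2\lambda}b\quad(n\le j\le N),\qquad t_n\le\frac4\lambda\sum_{j=n}^{N-1}\frac{L_j}{\mu_j},\label{H1}\\
\norm{\zeta_n(t)}_{2,-3/2}\le K\eta\,e^{\lambda'\mu_n(t-t_n)}\qquad(0\le t\le t_n).\label{H2}
\end{gather}
\end{theorem}

\begin{proof}
For $n=N$ we take $t_N=0$ and use \eqref{init}. Assume the statement for $n+1$. Let $\tau=\mu_n(t-t_{n+1})$, let a dot denote $d/d\tau$, and write
\[
\epsilon=\epsilon_n,\qquad a=a_n,\qquad Z=\norm{\zeta_n}_{2,-3/2}.
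\]
Let $\bar Z(\tau)$ and $\bar a(\tau)$ be the suprema of $Z$ and $|a|$ over the whole past. Thus $\bar Z=(\varrho/\ell_n)^{5/2}$. The induction hypothesis says that
\begin{equation}\label{past}
\bar Z(\tau)\le K\eta\,\epsilon^{5/2}e^{Q\lambda'\tau}\qquad(\tau\le0).
\end{equation}
For $\tau\ge0$ we put
\begin{gather*}
\hat Z(\tau)=\sup_{\tau'\le\tau}e^{\lambda'(\tau-\tau')}Z(\tau'),\qquad
\hat a(\tau)=\sup_{0\le\tau'\le\tau}e^{\lambda'(\tau-\tau')}|a(\tau')|,\\
m(\tau)=\sup_{0\le\tau'\le\tau}e^{\lambda'(\tau-\tau')}a_{n+1}(\tau').
\end{gather*}
Continue the solution until the first time $\tau_*>0$ at which equality occurs in one of
\begin{equation}\label{stop}
\norm\zeta_{2,1}\le h,\qquad Z\le\tfrac12,\qquad|a|\le\eta,\qquad\tau\le4L_n/\lambda .
\end{equation}
By \eqref{n0}, these conditions imply \eqref{boot}. We shall show that $a(\tau_*)=\eta$.

On $[0,\tau_*]$ we have $a_j\in[\eta,2\lambda/b]$ for $j>n$. For $j<n$ we have $|a_j|\le C(\ell_n/\ell_j)^{5/2}Z=o(1)$. So \eqref{slave} gives $\norm\zeta_{2,1}\le C\lambda<h$, and the first inequality in \eqref{stop} is strict. It also gives $|\zeta|_2\le C\eta r$ on the supports of $\chi_0,\dots,\chi_n$. Finally, $a_{n+1}\ge\eta$ implies $\varrho\ge c\eta^{2/5}\ell_{n+1}>\ell_{n+2}$. Hence $\Sigma\le Q\mu_n$ on $[0,\tau_*]$.

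\medskip
\emph{Step 1: the size of the disturbance.} We claim that on $[0,\tau_*]$
\begin{equation}\label{Zhat}
\hat Z\le C_0\big(K\eta\,\epsilon^{5/2}e^{\lambda'\tau}+\epsilon^{5/2}m+\hat a\big),
\end{equation}
with $C_0$ independent of $K$. All norms in this step have the weight $r^{-3/2}$.

By Lemma \ref{inertia} and \eqref{fbound}, the norms of $V_n$ and $\na\pi_n$ are $O(\bar Z)$. The rescaled fields $R$ and $f-\LL_{c_0}\zeta$ have norms $o(1)\bar Z$. Localize as in \eqref{loc}, and this time treat all nonlinear terms as errors. For $j\le n$, the fields $y^j=\chi_j\zeta_n$ satisfy
\[
\norm{y^j-\PP y^j}+\norm{\PP\dot y^j-Q^{j-n}\mathcal A_j\PP y^j}\le C\eta\bar Z .
\]
Here $\mathcal A_j$ is $\mathcal A$ conjugated by a dilation. The norm is homogeneous, so Lemma \ref{semi} applies to $\mathcal A_j$ with the same constants.

For $j<n$ the growth rate is at most $\lambda/Q\le\frac47\lambda<\lambda'$. For $j=n$, the component along $\phi$ is $a+o(1)Z$, and the remaining component is damped. Duhamel's formula gives
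\[
\sup_{j\le n}\norm{y^j(\tau)}\le C\big(e^{\lambda'\tau}Z(0)+|a|+\eta\lambda^{-1}\hat Z\big).
\]
Now use \eqref{damp} with $j=n+1$. After rescaling, $c_0-\gamma_{n+1}I$ vanishes for $\epsilon\le r\le\varkappa$. The region $r\ge\varkappa$ is controlled by the $y^j$. For $r\le2\epsilon$ we use \eqref{slave} on the cell $n+1$ and \eqref{boot} on the smaller cells, whose contribution is $o(1)\epsilon^{5/2}$. We obtain
\[
\dot Z\le-\tfrac12Z+C\sup_{j\le n}\norm{y^j}+C\epsilon^{5/2}a_{n+1}+o(1)\bar Z .
\]
Integrate, use \eqref{past}, and absorb the term $C\eta\lambda^{-1}\hat Z$. This proves \eqref{Zhat}.

We fix $K\ge2C_0$, large enough for the case $n=N$. From now on constants may depend on $K$. Since $m\ge\eta e^{\lambda'\tau}$, \eqref{Zhat} implies $\hat Z\le C(\epsilon^{5/2}m+\hat a)$.

\medskip
\emph{Step 2: the equation for $a$.} Let $\vartheta=\Sigma/\mu_n\ge1$. We claim that for all $\tau\le\tau_*$, including negative $\tau$,
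\begin{equation}\label{aeq}
|\dot a-\lambda a-\mathcal I|\le C\vartheta\bar Z^{6/5}+o(1)\big(\vartheta^2\epsilon^{1/2}\bar Z+\bar a\big),
\end{equation}
where
\[
\mathcal I=e^{-2kt}\sum_{j=n+1}^NQ^{j-n}\,\frac{\hat\ell_j}{\hat\ell_n}\int\phi\Big(\frac{\hat\ell_j}{\hat\ell_n}x\Big)\cdot\LL_D\zeta_j\,dx .
\]
By \eqref{lag} and \eqref{dual},
\[
\dot a=\int\phi\cdot\big(f_n+\mathcal F(\zeta_n,V_n,\pi_n)\big)+\langle R_n,\phi\rangle .
\]
The rescaled tensor $c_0/\mu_n$ is the sum of $\mathsf C$, the smaller cells, and a bounded tensor supported in $r\ge\varkappa/\epsilon_{n-1}$. Recall that $e^{-2kt}=1+o(1)$, and that $\ell_n\le\epsilon_{n-1}\le\epsilon^{1/3}$ because $L_n\le3L_{n-1}$. The contributions to $\dot a$ are as follows.
\begin{itemize}
\item The tensor $\mathsf C$ gives $e^{-2kt}(\lambda a+\int q\det\na\zeta_n)$, by \eqref{dual} and \eqref{area}. The smaller cells give $\mathcal I$.
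\item The exterior tensor gives at most $C\epsilon_{n-1}^{7/2}Z=o(1)\epsilon^{1/2}Z$.
\item The part of $\dv(F(t)(A^TA)(t'))$ which is linear in $\zeta$ is $\Delta\zeta(t)-\Delta\zeta(t')+\na\dv\zeta(t')$. So the linear part of the memory term in \eqref{force} gives $o(1)\bar a$.
\item The nonlinear terms come from $\mathcal F$, from the rest of the memory term, and from
\[
\int q\det\na\zeta_n=-\frac12\int\zeta_n\cdot(\cof\na\zeta_n)\na q .
\]
By \eqref{phi} and \eqref{Vbound}, they are at most $C\vartheta\int_0^\infty w_{\varrho/\ell_n}(r)^2\,dr\le C\vartheta\bar Z^{6/5}$.
\item By \eqref{Rbound}, $|\langle R_n,\phi\rangle|\le C\norm{R_n}_{2,1/2}\le C\vartheta^2\mu_n\ell_n^2\bar Z$. Here $\mu_n\ell_n^2\le C\ell_n^{15/8}\le C\epsilon^{5/8}$.
\end{itemize}
This proves \eqref{aeq}.

Since $|\phi|\le Cr^2$, we always have $|\mathcal I|\le C\epsilon^{1/2}Z$. For $\tau\ge0$ we can say more. The terms with $j\ge n+2$ add up to $o(1)\epsilon^3$. By \eqref{phi}, \eqref{slave} and the choice of signs in $\hat\ell_j$, the term $j=n+1$ equals
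\[
Q\epsilon^3\big(|\kappa_1\kappa_2|\,a_{n+1}+O(a_{n+1}^2)+o(1)\big).
\]
Together with Step 1 this shows that, on $[0,\tau_*]$,
\begin{equation}\label{key}
\begin{gathered}
\dot a=\lambda a+\mathcal I+E,\qquad c\epsilon^3a_{n+1}\le\mathcal I\le C\epsilon^3a_{n+1},\\
|E|\le\epsilon^3\big(Cm^{6/5}+o(1)m\big)+C\hat a^{6/5}+o(1)\big(\hat a+\bar a(0)\big).
\end{gathered}
\end{equation}

\medskip
\emph{Step 3: the effect of the past.} For $\tau\le0$ put $g=\epsilon^{-5/2}\bar Z$. By \eqref{past}, $g\le K\eta e^{Q\lambda'\tau}\le1$. Since $\varrho=g^{2/5}\ell_{n+1}$, we have $\vartheta\le Cg^{-1/20}$. So \eqref{aeq} gives
\[
|\dot a|\le(\lambda+o(1))\bar a+\epsilon^3\big(Cg+o(1)g^{9/10}\big).
\]
At $t=0$, the field $\zeta_n$ is supported in $r\le C_\eta\ell_N/\ell_n$, and $Z\ge c\eta(\ell_N/\ell_n)^{5/2}$. As $|\Delta\phi|\le Cr^2$, at that time $|a|\le C_\eta(\ell_N/\ell_n)^5=o(1)\epsilon^3g$. Since $\frac9{10}Q\lambda'\ge1.05\lambda$, Gronwall's inequality gives
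\begin{equation}\label{a0}
\bar a(0)\le C\eta\lambda^{-1}\epsilon^3 .
\end{equation}

\medskip
\emph{Step 4: the amplitude becomes positive.} Let $\eta_1=\lambda/(20b)$. By \eqref{ampl},
\[
\tfrac32\lambda a_{n+1}\le\dot a_{n+1}\le3\lambda a_{n+1}
\]
until $a_{n+1}$ reaches $\eta_1$. During this period $\tau\le C_{\lambda,\eta}$ and $m=a_{n+1}$. By \eqref{key}, \eqref{a0} and Gronwall's inequality, $\hat a\le C_{\lambda,\eta}\epsilon^3$, and so $Z=o(1)$. The inequalities \eqref{stop} therefore remain strict, and $a_{n+1}$ reaches $\eta_1$ at a time $\tau_1<\tau_*$.

On $[0,\tau_1]$ we have $|E|\le(C\lambda^{1/5}+o(1))\epsilon^3a_{n+1}$. For small $\lambda$, this gives $\dot a\ge\lambda a+c\epsilon^3a_{n+1}$. For small $\eta$ we have $\lambda\tau_1\ge1$. Also $e^{\lambda\tau_1}\le(\eta_1/\eta)^{2/3}$, and $a_{n+1}\ge e^{-3}\eta_1$ on $[\tau_1-1/\lambda,\tau_1]$. Hence
\[
a(\tau_1)\ge\frac{\epsilon^3}\lambda\big(c\eta_1-C\eta^{1/3}\eta_1^{2/3}\big)\ge c_1\epsilon^3
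\]
if $\eta$ is small enough. The constant $c_1>0$ does not depend on $\lambda$ or $\eta$.

\medskip
\emph{Step 5: the cell buckles.} Starting at $\tau_1$, and as long as $\dot a\ge0.9\lambda a$, we have
\[
a\ge c_1\epsilon^3e^{0.9\lambda(\tau-\tau_1)},\qquad m\le C\lambda e^{\lambda'(\tau-\tau_1)},\qquad
\hat a\le a+C_{\lambda,\eta}\epsilon^3e^{\lambda'(\tau-\tau_1)} .
\]
Since $\frac65\lambda'=0.8\lambda$, the bound for $E$ in \eqref{key} is at most
\[
\big(C\lambda^{6/5}+C\eta^{1/5}+o(1)\big)a\le0.05\lambda a .
\]
That bound is continuous in $\tau$, and $\mathcal I\ge0$. So $\dot a\ge0.9\lambda a$ on all of $[\tau_1,\tau_*]$. As $a\le\eta$, it follows that
\[
\tau_*\le\frac{10L_n}{3\lambda}+C_{\lambda,\eta}<\frac{4L_n}\lambda,\qquad
\epsilon^{5/2}e^{\lambda'\tau_*}\le C_{\lambda,\eta}\,\epsilon^{5/2-20/9}=o(1).
\]
Now \eqref{Zhat} gives $\hat Z(\tau_*)\le C_0(\eta+o(1))\le K\eta<\frac12$. The only possible equality in \eqref{stop} is therefore $a(\tau_*)=\eta$. Put $t_n=t_{n+1}+\tau_*/\mu_n$. Then \eqref{H1} holds, and the bound on $\hat Z(\tau_*)$ is \eqref{H2}.
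\end{proof}

\section{Nonuniqueness and uniqueness}\label{final}

\begin{proof}[Proof of Theorem \ref{main}\textup{(b)}]
We first take $t_0=0$. By \eqref{Vbound}, the approximating solutions satisfy
\begin{equation}\label{unif}
|u|_2+|\pa_t\zeta|_2\le C\min\big(r\mu(r),r^{-3/2}\big)
\end{equation}
on $[0,t_{n_0}]$, uniformly in $N$. So $\pa_ta_{n_0}$ is bounded independently of $N$. Since $a_{n_0}$ goes from $o(1)$ to $\eta$, there is $T\in(0,1/(2L)]$ with $t_{n_0}\ge T$ for all $N$.

By Lemma \ref{stokes}(iii), $\pa_tu$ is bounded on compact subsets of $\R^2\setminus\{0\}$, uniformly in $N$. Along a subsequence, $u$ and $\zeta$ therefore converge in $C([0,T];C^2_{\rm loc}(\R^2\setminus\{0\}))$. Their initial values tend to zero, because $\varrho(0)\le\ell_N$. The limit solves \eqref{eul}, \eqref{force} with the full datum \eqref{datum}. It satisfies \eqref{area}, \eqref{unif} and $|\zeta|_2\le C\min(\lambda r,r^{-3/2})$. In particular $X(t)$ is area preserving and uniformly bi-Lipschitz.

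Define $\sigma$ by \eqref{stress}. Then $\sigma+\gamma I$ is positive definite, \eqref{bounds} holds, and \eqref{sys} holds away from the origin. Near the origin $\sigma$, $\na u$ and the pressure are $O(r^{-1/8})$. So the fluxes through small circles tend to zero, and \eqref{sys} holds in distributions on $\R^2$.

Since $\sigma\in L^\infty(0,T;L^2)$, the velocity satisfies the energy equality of the planar Navier-Stokes equations,
\begin{equation}\label{NSen}
\tfrac12\norm{u(t)}_{L^2}^2+\int_0^t\norm{\na u}_{L^2}^2\,dt'=-\int_0^t\!\!\int\sigma:\na u\,dx\,dt' .
\end{equation}
By \eqref{bounds} we may integrate the trace of the stress equation. Combined with \eqref{NSen}, this gives \eqref{energy}.

Let $0<t\le T$. Choose $n\ge n_0$ with $\frac4\lambda\sum_{j\ge n}L_j/\mu_j<t$. By Theorem \ref{cascade} and Lemma \ref{local}, $a_n(t)\ge\eta$ for every $N>n$. This inequality passes to the limit by dominated convergence. Hence $X(t)\ne\mathrm{Id}$.

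For $0<t_0<T$, start the approximating solutions at time $t_0$, and put $\zeta(t')=0$ for $t'<t_0$ in \eqref{force}. By \eqref{n0} all times remain below $1/L$, so every estimate is unchanged. The limit has $u(t_0)=0$ and $\zeta(t_0)=0$. Joined to \eqref{rest}, it is the required solution.
\end{proof}

The converse is an Osgood argument, in the spirit of Yudovich \cite{Y}.

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
Let $(u,\sigma)$ be a Lagrangian solution. No symmetry is assumed, and constants may depend on the solution. Put $y(t)=\int_0^t\norm{\na u}_{L^2}\,dt'$. Since $\pa_tF=(\na u\circ X)F$ and $F$ is bounded,
\[
\norm{\pa_tF}_{L^2}\le Cy',\qquad\norm{\na\zeta}_{L^2}\le Cy .
\]
So $M=\gamma I+e^{-2kt}\sigma_0+\tilde M$ with $\norm{\tilde M}_{L^2}\le Cy$. In particular $\sigma\in L^\infty(0,T;L^2)$, and \eqref{NSen} holds. In Lagrangian variables,
\[
\int\sigma:\na u=\frac12\int M:\pa_t(F^TF).
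\]
By \eqref{area} and $\dv\sigma_0=\na p_0$, the elastic energy has no linear part:
\begin{gather*}
\tr(F^TF-I)=|\na\zeta|^2-2\det\na\zeta,\\
\int\sigma_0:(F^TF-I)=\int\big(\tr(\na\zeta\,\sigma_0\na\zeta^T)-2p_0\det\na\zeta\big).
\end{gather*}
Insert these identities into \eqref{NSen} and integrate by parts in time. The term $\tilde M$ contributes at most $Cy^2$. When $0<y(t)\le1$ we obtain
\[
\int_0^t(y')^2\,dt'\le Cy(t)^2+C\sup_{t'\le t}\int S(|x|)\,|\na\zeta(t')|^2\,dx\le Cy(t)^2S\big(y(t)^2\big).
\]
In the last step we split the integral at $|x|=y(t)^2$ and used the boundedness of $\na\zeta$ on the inner disk.

Suppose $y$ is not identically zero. For large $j$, let $t_j$ be the first time at which $y=2^{-j}$. The Cauchy-Schwarz inequality on $[t_{j+1},t_j]$ gives $t_j-t_{j+1}\ge c/S(4^{-j})$. The left sides have a finite sum. The right sides do not, since $\int_0^1dr/(rS(r))=\infty$. Hence $u=0$, and \eqref{stress} gives $\sigma=e^{-2kt}\sigma_0$.
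\end{proof}

\end{document}
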